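# Exponentially Small String Tension in Four-Dimensional Lattice Yang–Mills Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the string tension of Wilson's lattice gauge theory on $\mathbb Z^4$ is at most $e^{-c\beta}$ at weak coupling. The bound holds for every compact gauge group $G\subset U(N)$ and every translation-invariant Gibbs state. For $SU(N)$, exponential smallness in $\beta$ is the behavior predicted by asymptotic freedom. We introduce a Gaussian auxiliary field and use Reflection Positivity to obtain a concentration inequality for its Lipschitz functions. Combining this inequality with a second-order stability estimate for a block-spin map, we show that the block curvature stays small through $c\beta$ dyadic scales. Wilson loops therefore obey a perimeter lower bound up to an exponentially large size.

## 1 Introduction

Wilson's lattice gauge theory [Wil74] describes confinement through the area law: the expectation of an $R\times T$ loop should decay like $e^{-\sigma RT}$, where $\sigma=\sigma(\beta)$ is the string tension. For $SU(N)$ in four dimensions, asymptotic freedom [GW73, Pol73] predicts
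$$-\log\sigma(\beta)\sim\frac{24\pi^2}{11N}\,\beta\qquad(\beta\to\infty),\tag{1.1}$$
in the normalization of Section 2. This has been supported numerically since [Cre80]. The prediction has two halves. One is that $\sigma$ is positive. The other is that $\sigma$ is exponentially small, so that the confinement length is exponentially large in lattice units. This paper concerns the second half.

The area law is known at strong coupling [OS78, CNS25] and under mixing assumptions [Cha21]. At weak coupling, the precise results are mostly abelian. The four-dimensional $U(1)$ theory does not confine [Gut80, FS82], while the three-dimensional one does [GM82, Tom26]. For non-abelian groups, Bałaban's Renormalization Group analysis [Bal85, Bal89] proves ultraviolet stability in finite volume, but does not bound Wilson loops in infinite-volume states.

Reflection Positivity gives non-perturbative information directly in infinite volume. It underlies Gaussian Domination [FSS76] and Chessboard Estimates [FILS78], and it was established for gauge theories in [OS78]. Its consequences include deconfinement at high temperature [BS83], concavity of the quark potential [Bac86], and Seiler's bound $W(R,T)\ge W(1,1)^{RT}$ [Sei78]. The last of these bounds $\sigma$ by a quantity of order $1/\beta$. To our knowledge, no bound smaller than a power of $1/\beta$ has been published for $SU(N)$ in four dimensions.

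In this work we prove that $\sigma(\beta)\le e^{-c\beta}$. We combine an auxiliary field with Reflection Positivity, as do Fabbri and Goller [FG26] for lattice Gross–Neveu models. They pass to a Hubbard–Stratonovich field, establish Reflection Positivity, and deduce that unfavorable field values have probability exponentially small in the number of flavors. Here $\beta$ plays the role of the number of flavors. The unfavorable event is a large curvature at some length scale, and a bound $e^{-c\beta}$ on its probability pays for $c\beta$ scales.

The main difficulty is that four dimensions is marginal. The block curvature has size $\beta^{-1/2}$ at every scale. A relative loss of this size at each step would stop the induction after $\beta^{1/2}$ steps. We show that the first-order losses cancel, leaving losses of average size $1/\beta$.

Several tools are borrowed. The block map is a smoothed version of Bałaban's averaging [Bal85]. Diagonal reflections were used for infrared bounds in [AD21] and for the Wilson action in [KZ23]. Passing from periodic boxes to all Gibbs states is in the spirit of [BK06]. The cancellation uses a normal form, as in [Sha85], and a Bellman function of the type used for Carleson embeddings [NTV01].

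The paper has three main steps:

1. a *concentration inequality* for nonlinear observables, valid at every coupling;
2. a *Lipschitz bound for the iterated block map*, uniform in the number of steps;
3. a *lower bound on Wilson loops*, implying exponential smallness of the string tension.

Section 2 defines the model and states the result. Section 3 treats Reflection Positivity and concentration. Section 4 introduces the block fields and derives the theorem from a bound on their curvature, which is proved in Section 5. Appendix A proves Gaussian Domination, and Appendix B analyzes the block map.

**Outlook.** We do not prove that $\sigma>0$, and our constant $c$ is not the one in (1.1). It would also be interesting to obtain an exponential upper bound on the deconfinement temperature by the same method.

## 2 The Model

**Conventions.** Let $G$ be a closed subgroup of $U(N)$. Matrices carry the scalar product $\langle X,Y\rangle=\operatorname{Re}\operatorname{tr}X^*Y$ and its norm $\|\cdot\|$. Families of matrices carry the corresponding $\ell^2$ norm. Sites of $\mathbb Z^4$ are written $x=(x_0,x_1,x_2,x_3)$, and $\tau_z$ denotes translation by $z$. Constants $c,C>0$ depend only on $N$, unless a subscript indicates otherwise.

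**General Set-Up.** A configuration assigns to each link a matrix $U_{xy}\in G$, with $U_{yx}=U_{xy}^*$. We write $U(\gamma)$ for the product along a path and $U_p$ for the product around a plaquette. Gauge transformations act by $U_{xy}\mapsto u_xU_{xy}u_y^{-1}$. A matrix-valued function is *covariant from $x$ to $y$* if it transforms in this way.

A *Gibbs state* is a solution of the DLR equations for the weight
$$\prod_p e^{-\frac\beta2\|U_p-1\|^2}\ \propto\ \prod_p e^{\beta\operatorname{Re}\operatorname{tr}U_p}$$
with respect to Haar measure. It is *periodic* if it is invariant under a finite-index group of translations. Every translation-invariant Gibbs state is a mixture of ergodic ones [Geo11, Ch. 14].

Let $\langle\cdot\rangle_\Lambda$ be the measure on a box or parallelepiped $\Lambda$ with free boundary conditions. The marginal of a Gibbs state $\mu$ on $\Lambda$ has density between $e^{\pm C_\beta|\partial\Lambda|}$ with respect to it. By Jensen's inequality, every bounded function $B$ of the links of $\Lambda$ satisfies
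$$\mu(B)\le\log\langle e^B\rangle_\Lambda+C_\beta|\partial\Lambda|.\tag{2.1}$$

**Auxiliary fields.** For unitary $H,H'$ and a standard Gaussian matrix $\phi$, the Hubbard–Stratonovich identity reads
$$e^{\beta\langle H,H'\rangle}=\mathbb E_\phi\Big[e^{\sqrt\beta\langle\phi,H\rangle-\beta N/2}\,e^{\sqrt\beta\langle\phi,H'\rangle-\beta N/2}\Big].\tag{2.2}$$
Our observables will be functions of the auxiliary link field
$$X_{xy}=U_{xy}+\xi_{xy},\qquad\xi_{yx}=\xi_{xy}^*.$$
The $\xi$'s are centered Gaussian complex matrices, independent of each other and of $U$, with variance $1/\beta$ in each real coordinate. We write $\mathbb P,\mathbb E$ for the joint law of $(U,\xi)$, and $\bar g(U)=\mathbb E_\xi\,g(U+\xi)$.

**Order parameter.** For an $R\times T$ rectangle $\gamma$ in any fixed coordinate plane, set
$$W_\mu(R,T)=\tfrac1N\,\mu\big(\operatorname{Re}\operatorname{tr}U(\gamma)\big),\qquad\sigma_\mu=\limsup_{R,T\to\infty}\frac{-\log W_\mu(R,T)}{RT},$$
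where the limit is taken along even $R,T$.

### 2.1 Main result

**Theorem 1 (Exponentially small string tension).** *There exist $\beta_0,c,C>0$, depending only on $N$, such that the following holds for every closed subgroup $G\subset U(N)$ and every $\beta\ge\beta_0$. For every translation-invariant Gibbs state $\mu$ on $\mathbb Z^4$ and all even $R,T\ge2$,*
$$W_\mu(R,T)\ \ge\ \exp\big(-C(R+T)-e^{-c\beta}RT\big).\tag{2.3}$$
*In particular, $\sigma_\mu\le e^{-c\beta}$.*

**Remark 1.**

1. **Interpretation.** By (2.3), the quark potential is at most $C+e^{-c\beta}R$. It stays bounded, uniformly in $\beta$, up to distance $e^{c\beta}$. If (1.1) is correct, only the value of $c$ can be improved for $SU(N)$.
2. **States.** Uniqueness of the Gibbs state is not known at weak coupling, and we do not assume it. The theorem covers all limits of periodic boxes.

## 3 Reflection Positivity

We call $\{x_0=0\}\cong\mathbb Z^3$ the *slice*. The results of this section hold for every $\beta>0$.

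**Definition 1 (Mirror).** A mirror is a hyperplane $x_\alpha=n$ or $x_\alpha\pm x_{\alpha'}=n$, with $n\in\mathbb Z$. We denote its reflection by $\theta$ and call one of its closed half-spaces the positive side. A function *lives on* a set if it depends only on links contained in that set.

**Definition 2 (Admissible function).** A real function $g(X)$ is admissible if it is bounded, gauge invariant, $K$-Lipschitz, and lives on a cube of the slice with $\ell$ sites per side. We put $s(g)=K\sqrt{\ell/\beta}$.

**Theorem 2 (Reflection Positivity on the slice).** *Let $\mu$ be a translation-invariant Gibbs state, and let $\theta$ be a mirror not involving $x_0$. Let $F(U)$ be real, continuous, local and gauge invariant, and suppose that it lives on the slice. Then:*

1. $\mu(\theta F)=\mu(F)$;
2. *$\mu(F)\ge0$ if $F=\sum_iA_i\,\theta A_i$, a finite sum with real continuous local $A_i$ living on the positive side.*

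**Theorem 3 (Concentration).** *If $\mu$ is an ergodic Gibbs state and $g$ is admissible, then*
$$\mathbb P\big(|g(X)-\mathbb Eg(X)|>t\big)\le2e^{-ct^2/s(g)^2}.$$

Axis and diagonal mirrors require differently shaped tori. We therefore estimate all periodic Gibbs states $\nu$ at once, using the norm
$$[F]=\sup_\nu\,\sup_{q\ge2}\,q^{-1/2}\|F\|_{L^q(\nu)}.$$
This norm is invariant under lattice symmetries.

### 3.1 Slow variation of observables

**Lemma 3.1 (Gaussian Domination).** *If $g$ is admissible and $K$-Lipschitz, then $[\tau_{ne_0}\bar g-\bar g]\le CK\sqrt{|n|/\beta}$ for all $n\in\mathbb Z$.*

The proof is in Appendix A.

**Lemma 3.2 (Selection of a symmetric state).** *Let $\theta$ be any mirror and $\mu$ a periodic Gibbs state. Let $B\ge0$ be continuous, local, and live on the positive side. There is a periodic Gibbs state $\nu$ with $\nu(B)\ge\frac12\mu(B)$ such that*
$$\nu(A\,\theta A)\ge0,\qquad\|A\|_{L^q(\nu)}\le\tfrac32\|A+\theta A\|_{L^q(\nu)}\tag{3.1}$$
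*for all $q\ge2$ and all real continuous local $A$ living on the positive side. Consequently,*
$$[A]\le3\,[A+\theta A].\tag{3.2}$$

*Proof.* Let $\mathcal L$ be the lattice generated by the primitive normal vector of the mirror and the integer vectors parallel to the mirror. Let $P$ be a large even multiple of the period of $\mu$. For even $M$, consider the theory on $\mathbb Z^4/MP\mathcal L$, with its weight multiplied by
$$\exp\Big(\lambda\sum_{z\in P\mathcal L/MP\mathcal L}\tau_z(B+\theta B)\Big),\qquad\lambda=M^{-1/2}.$$

The reflection fixes two parallel mirrors, which cut this torus into two halves. Since $P$ is large, each added term lives on one half. The only factors coupling the halves come from plaquettes cut by a diagonal mirror. They have the form $e^{\beta\langle H,\theta H\rangle}$, where $H$ is a product of two links.

Apply (2.2) to these factors. Given the fields $\phi$ and the links in the mirrors, $A$ and $\theta A$ are independent and identically distributed. This proves the first inequality in (3.1) on the torus. For the second, take three conditionally independent copies of $A$ and use
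$$2A_1=(A_1+A_2)+(A_1+A_3)-(A_2+A_3).$$

Let $Z_\lambda$ and $\nu_M$ be the perturbed partition function and measure. Convexity of $\log Z_\lambda$, together with (2.1) on a fundamental domain, gives
$$2\lambda M^4\nu_M(B)\ge\log(Z_\lambda/Z_0)\ge\lambda M^4\mu(B+\theta B)-O(M^3).$$
Let $M\to\infty$ along a subsequence. Since $\lambda\to0$, the limit $\nu$ is a periodic Gibbs state, and it has the required properties. Taking $B=|A|^q$ proves (3.2). ∎

**Lemma 3.3.** *If $g$ is admissible on a cube of side $\ell$, then $[\tau_z\bar g-\bar g]\le Cs(g)$ for all $z\in\mathbb Z^4$ with $|z|_\infty\le\ell$.*

*Proof.* Translations in direction $0$ are covered by Lemma 3.1. Place the cube at $\{0\}\times\{0,\dots,\ell-1\}^3$, and let $\theta$ exchange $x_0$ and $x_\alpha$. Put $F=\bar g$ and $F'=\tau_{\ell e_0}F$. Then $A=F-\theta F'$ lives on $\{x_\alpha\ge x_0\}$, and
$$A+\theta A=(F-F')+\theta(F-F').$$
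By (3.2) and Lemma 3.1, $[A]\le Cs(g)$. Hence $[F-\theta F]\le Cs(g)$.

The function $\theta F$ lives on $\{x_\alpha=0\}$, so Lemma 3.1 controls its translations in direction $\alpha$. The triangle inequality transfers that bound to $F$. ∎

### 3.2 Proof of Theorem 2

Let $O$ be the average of $\tau_zF$ over an $\ell\times\ell$ box of translations parallel to both the slice and the mirror. Fix a vector $z_*$ normal to the mirror, independent of $\ell$, such that $O^+=\tau_{z_*}O$ lives on the positive side. We claim that
$$[O-\tau_{\pm z_*}O]\to0\qquad(\ell\to\infty).\tag{3.3}$$

Indeed, $F$ is uniformly approximated by real trigonometric polynomials in the matrix entries. Each of these has the form $\bar g$ for another trigonometric polynomial $g$. Averaging $g$ over gauge transformations makes it admissible. For fixed $g$, the average of its $\ell^2$ translates has Lipschitz constant $O(1/\ell)$ and lives on a cube of side $O(\ell)$. Lemma 3.3 now gives (3.3).

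For Item 1, we may assume that $\theta F=-F$. Then $[O^++\theta O^+]\to0$ by (3.3). By (3.2), $\mu(F)=\mu(O^+)\to0$.

For Item 2, we have $\theta F=F$. Put $B=\max(-O^+,0)$, and take $\nu$ from Lemma 3.2 applied to $B^3$. By (3.1) and (3.3),
$$0\le\nu(O\,B\,\theta B)=-\nu(B^3)+o(1).$$
Thus $\mu(B^3)\to0$, and $\mu(F)=\mu(O^+)\ge-\mu(B)\to0$. ∎

### 3.3 Proof of Theorem 3

Put $g_0=g$. Let $g_{n+1}$ be the average of the eight translates of $g_n$ by $2^n\ell\,\{0,1\}^3$ in the slice. They depend on disjoint sets of links, so the Lipschitz constant drops by a factor $\sqrt8$. Hence $s(g_n)\le2^{-n}s(g)$.

By Lemma 3.3, $[\bar g_{n+1}-\bar g_n]\le C2^{-n}s(g)$. The same lemma shows that the limit of $\bar g_n$ in $L^2(\mu)$ is translation invariant. By ergodicity, it equals $\mu(\bar g)$. Therefore
$$\|\bar g-\mu(\bar g)\|_{L^q(\mu)}\le C\sqrt q\,s(g).$$
Conditionally on $U$, Gaussian concentration gives the same bound for $g(X)-\bar g(U)$. These moment bounds imply the theorem. ∎

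## 4 Lower Bound on Wilson Loops

From now on we work in the slice, with directions $\alpha=1,2,3$.

**Block fields.** For $u\in\mathbb Z^3$, let $\gamma_u$ be the path from $0$ to $u$ that moves successively in directions $1,2,3$. Put $w(u)=2^{-3-|u|_1}$ on $\{-1,0,1\}^3$, and $w=0$ elsewhere. Then
$$\sum_{u\in v+2\mathbb Z^3}w(u)=\tfrac18\qquad\text{for every }v.\tag{4.1}$$
The same is true of the convolution of $w$ with any probability distribution.

For a configuration $V$ of unitary matrices, define
$$(SV)_{xy}=\exp\Big(\sum_uw(u)\operatorname{Log}\big[V(x+\gamma_u)\,V_{x+u,y+u}\,V(y+\gamma_u)^{-1}V_{xy}^{-1}\big]\Big)V_{xy}.$$
Here $\operatorname{Log}$ is the principal logarithm, with the eigenvalue $-1$ sent to $0$. The map $S$ commutes with link reversal, gauge transformations, translations, axis reflections and direct sums.

Let $U^0$ be the unitary polar part of $X$, which is almost surely well defined. For neighbors $z,z'$, let $U^{k+1}_{zz'}$ be the product of $S^2U^k$ along the segment from $2z$ to $2z'$. A site $z$ of level $k$ represents the original site $2^kz$. A link of level $k$ depends only on links within $\ell^\infty$-distance $2(2^k-1)$ of the segment it represents.

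### 4.1 Field-size decomposition

We measure the local curvature and the curvature accumulated over previous scales by
$$\delta_j(z)^2=\sum_{p\subset2z+[-10,10]^3}\|U^j_p-1\|^2,$$
$$\Omega^0_\alpha=0,\qquad\Omega^{j+1}_\alpha(z)=\sum_vp_\alpha(v)\,\Omega^j_\alpha(2z+v)+\delta_j(z)^2.\tag{4.2}$$
Here $p_\alpha=w*w*\frac12(\mathbf 1_0+\mathbf 1_{e_\alpha})$. The quantity $\Omega^j_\alpha(z)$ depends on links within distance $6\cdot2^j$ of $2^jz$.

Let $Q_k(r)=[-2^kr,2^kr]^3$, and fix a small $\varepsilon>0$. The *small-field region* $\mathcal G_k(r)$ is defined by two conditions:

1. every $X_{xy}$ in $Q_k(r+6)$ has all singular values at least $\frac12$;
2. $\Omega^j_\alpha(y)\le\varepsilon$ for all $\alpha$, all $1\le j\le k$, and all $y$ with $2^jy\in Q_k(r)$.

**Proposition 4.1 (Structural properties of the block map).** *There is $\varepsilon>0$ such that the following hold for every $k\ge0$.*

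1. *Let $X,X'\in\mathcal G_k(r+50)$. After a unitary gauge transformation of $U'^k$, all links $e$ in $[-r,r]^3$ satisfy*
$$\|U^k_e-U'^k_e\|\le C\,2^{-k/2}\|X-X'\|_{Q_k(r+2)}.$$
2. *The function $\Omega^{k+1}_\alpha(0)^{1/2}$ is $C2^{-k/2}$-Lipschitz on $\mathcal G_k(70)$.*
3. *Let $\theta$ be the mirror $x_1=0$. For $y$ in the mirror, let $\mathsf T_k(y)$ be the product of $U^k$ along the segment from $y+2e_1$ to $y-2e_1$. There is a finite convex combination*
$$\mathsf A_k(y)=\sum_\omega\pi_\omega\,\Xi_\omega\,(\theta\Xi_\omega)^*$$
*such that, in every translation-invariant state,*
$$\mathbb E\|\mathsf A_k(y)-\mathsf T_k(y)\|\le C\beta^{-1/2}+C\sum_{j<k}\mathbb E\,\delta_j(0)^2.$$
*Each $\Xi_\omega$ is unitary and covariant from $2^k(y+2e_1)$ to a mirror site $x_\omega$, with $|x_\omega-2^ky|_\infty\le2^{k+1}$. It is a function of $X$ living on $\{x_1\ge2\}$, within distance $C2^k$ of $2^ky$, multiplied on the right by the two links $U$ from $x_\omega+2e_1$ to $x_\omega$. The same statement holds for the other axes.*

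The proof is in Appendix B. The probabilistic input for Theorem 1 is the following.

**Proposition 4.2.** *There are $\beta_0,c_0,C_*>0$ such that, for $\beta\ge\beta_0$, every ergodic Gibbs state and $0\le k\le c_0\beta$,*
$$\mathbb E\|U^k_p-1\|^2\le\begin{cases}C\beta^{-1}\log\beta,&k=0,\\ C_*\beta^{-1},&k\ge1,\end{cases}\qquad\mathbb E\|\mathsf A_k(y)-\mathsf T_k(y)\|\le10^{-5}.\tag{4.3}$$

We prove it in Section 5, after deducing the main result.

### 4.2 Proof of Theorem 1

It suffices to treat ergodic $\mu$ and rectangles in the $(1,2)$-plane. Let $\Phi,\Psi$ be continuous local functions living on the slice and on the positive side of a mirror, both covariant between the same two mirror sites. By Theorem 2,
$$(\Phi,\Psi)_\theta=\tfrac1N\,\mu\big(\operatorname{Re}\operatorname{tr}\Phi\,(\theta\Psi)^*\big)$$
is a symmetric, positive semidefinite form. It therefore obeys the Cauchy–Schwarz inequality. If $\Phi$ is a contraction, then $(\Phi,\Phi)_\theta\le1$.

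**Step 1: A long string with large norm.** Fix $k\le c_0\beta$, and let $\theta$ be the mirror $x_1=0$. Put $y=0$ and $y'=5e_2$. Let $Y$ be the product of $U^k$ from $y+2e_1$ to $y'+2e_1$. Then $Y\,\mathsf T_k(y')(\theta Y)^*\mathsf T_k(y)^*$ is the holonomy of a $4\times5$ rectangle at level $k$. By (4.3), for large $\beta$,
$$\tfrac1N\,\mathbb E\operatorname{Re}\operatorname{tr}\big(Y\,\mathsf A_k(y')(\theta Y)^*\mathsf A_k(y)^*\big)\ge\tfrac12.$$
Expand both convex combinations. The fields $\xi$ used on the two sides are independent. Hence, for some $\omega,\omega'$, the contraction $\Phi=\mathbb E_\xi[\Xi_\omega^*Y\Xi_{\omega'}]$ satisfies $(\Phi,\Phi)_\theta\ge\frac12$.

This function consists of two straight legs of length $2$, starting at $x=x_\omega$ and $x'=x_{\omega'}$, joined by a function living on $\{x_1\ge2\}$. We call that function the *cap*. Note that $2^k\le x_2'-x_2\le9\cdot2^k$.

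**Step 2: Extending the legs.** Let $\Phi_t$ have legs of length $t\ge0$, with the cap translated accordingly. Put $\mathcal W(t)=(\Phi_t,\Phi_t)_\theta$. Translation invariance gives $\mathcal W(t)=(\Phi_{2t},\Phi_0)_\theta$, so $\mathcal W(t)^2\le\mathcal W(2t)$. Since $\mathcal W(2)\ge\frac12$,
$$\mathcal W(t)\ge2^{-t/2}\qquad(t=2,4,8,\dots).\tag{4.4}$$

**Step 3: Creating corners.** Put $\rho=2^k$. Translate the loop in direction $2$ so that the leg through $x'$ lies at $x_2=\rho$. The other leg then lies at $x_2\le0$. Choose a power of two $t\le C\rho$ so large that the whole loop lives on $\{|x_2|\le t\}$.

Apply Cauchy–Schwarz in the mirror $x_1=x_2$, and keep the half in $\{x_1\le x_2\}$. This bounds $\mathcal W(t)^2$ by the expectation of the loop formed by that half and its reflection.

The part of the new loop in $\{x_1+x_2\ge0\}$ consists of just two straight segments, from $(-\rho,\rho)$ to $(\rho,\rho)$ to $(\rho,-\rho)$. Apply Cauchy–Schwarz in the mirror $x_1+x_2=0$, keeping this part. Together with its reflection, it forms a square. We obtain
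$$W_\mu(2\rho,2\rho)\ge\mathcal W(t)^4\ge e^{-C\rho}.\tag{4.5}$$

**Step 4: All even rectangles.** Axis mirrors give $W_\mu(R,2t)\ge0$ and
$$W_\mu(R,2t)^2\le W_\mu(R,2t-2)\,W_\mu(R,2t+2).$$
Also $W_\mu\le1$ and $W_\mu(R,0)=1$. Hence $F=-\log W_\mu$ is nondecreasing and concave in each even variable, and vanishes when either variable does.

Let $\ell=2^{\lfloor c_0\beta\rfloor+1}$. For $R,T\le\ell$, monotonicity and (4.5) give $F(R,T)\le C\max(R,T)$. In the remaining cases,
$$F(R,T)\le\max(1,R/\ell)\max(1,T/\ell)\,F(\ell,\ell)\le C(R+T)+CRT/\ell.$$
This proves (2.3). ∎

## 5 Proof of Proposition 4.2

We argue by induction on the scale. The constants are chosen in the order $\varepsilon$, $C_*$, $c_0$, $\beta_0$.

### 5.1 The first scale

A covering argument shows that the ball of radius $\beta^{-1/2}$ around the identity in $G$ has Haar measure at least $c\beta^{-N^2}$. Restricting every link to this ball gives $Z_\Lambda\ge e^{-C|\Lambda|\log\beta}$.

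Apply (2.1) to $B=\frac\beta2\sum_p\|U_p-1\|^2$ and let $\Lambda$ grow. This gives $\mu(\|U_p-1\|^2)\le C\beta^{-1}\log\beta$. Since $\|U^0_e-U_e\|\le C\|\xi_e\|$, the first bound in (4.3) holds for $k=0$.

Assume now that the first bound holds at all levels up to some $k\le c_0\beta$. For $j\le k$,
$$\mathbb E\,\Omega^{j+1}_\alpha(0)=\sum_{i\le j}\mathbb E\,\delta_i(0)^2\le C\Big(C_*c_0+\frac{\log\beta}\beta\Big).\tag{5.1}$$
Choose $c_0$ small and $\beta_0$ large. Then (5.1) is at most $\varepsilon/16$, and Proposition 4.1(3) gives the second bound in (4.3). It remains to bound the curvature at level $k+1$.

### 5.2 Large-field terms

Suppose that a gauge-invariant function $O$, with values in $[0,C]$, is $K$-Lipschitz on a gauge-invariant set $\mathcal G$. Then
$$g(X)=\min\Big\{C,\ \inf_{X'\in\mathcal G}\big(O(X')+K\|X-X'\|\big)\Big\}\tag{5.2}$$
is a gauge-invariant $K$-Lipschitz extension of $O|_{\mathcal G}$. In our applications $K=C2^{-j/2}$, and $O$ and $\mathcal G$ live on a cube of side $C2^j$. Thus $s(g)\le C\beta^{-1/2}$, *uniformly in $j$*.

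Define
$$b_0=\mathbb P(\|\xi_e\|>\tfrac12),\qquad b_j=\max_\alpha\mathbb P(\Omega^j_\alpha(0)>\varepsilon),\qquad B_j=\sum_{i\le j}8^{j-i}b_i.$$
Then $B_0\le Ce^{-c\beta}$, and a union bound gives $\mathbb P(\mathcal G_j(r)^c)\le C_rB_j$.

Suppose $j\le k$ and $B_j\le1/\beta$. Apply (5.2) to $\min\{1,\Omega^{j+1}_\alpha(0)^{1/2}\}$ on $\mathcal G_j(70)$, using Proposition 4.1(2). By (5.1), the extension has mean at most $\frac12\sqrt\varepsilon$. Theorem 3 gives
$$b_{j+1}\le CB_j+2e^{-c\beta}.$$
Consequently $B_j\le C^{j+1}e^{-c\beta}$ for $j\le k+1$. We decrease $c_0$ so that this is at most $1/\beta$ throughout the induction. In particular,
$$\mathbb P(\mathcal G_{k+1}(r)^c)\le C_r/\beta.\tag{5.3}$$

### 5.3 The mean curvature

Concentration controls the fluctuations of the block curvature. We use Reflection Positivity once more to control its mean. We treat the $(1,2)$-plane; the other planes are handled in the same way.

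For $a\in\mathbb Z$, let $H_a$ be the holonomy of $S^2U^k$ around the square $[a-1,a+1]\times[0,2]\times\{0\}$, based at $ae_1$. Up to its base point, $H_1$ is a plaquette of $U^{k+1}$. Let $Z_a$ be $H_a-H_a^*$, transported by conjugation to the origin along the first axis, using $U^k$. It belongs to the $N^2$-dimensional real space of anti-Hermitian matrices.

Put $M=3^{N^2}$, and consider $a,b\in5\mathbb Z$ with $|a|,|b|\le10M$. On $\mathcal G_{k+1}(10M+60)$, the relevant plaquettes of $U^k$ are close to the identity, so $S^2$ is Lipschitz there. By Proposition 4.1(1), the functions $\|Z_a\|$ and $\|Z_a-Z_b\|$ are $C2^{-k/2}$-Lipschitz on this set. Now (5.2), Theorem 3 and (5.3) give
$$\operatorname{Var}\|Z_a\|+\operatorname{Var}\|Z_a-Z_b\|\le C/\beta.\tag{5.4}$$
The constant does not depend on $k$ or $C_*$.

Let $r=\mathbb E\|Z_0\|$. We claim that $r\le C_1\beta^{-1/2}$ for a sufficiently large constant $C_1$. Suppose otherwise, and put $\eta=10^{-2}$. By (5.4) and (4.3), there is an event $\mathcal E$ of probability at least $1-\eta$ on which:

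- all the norms in (5.4) are within $\eta r$ of their means;
- $\|\mathsf A_k(0)-\mathsf T_k(0)\|\le\eta$.

For $a\ge5$, let $Y$ be $Z_a/\max(r,\|Z_a\|)$, transported to $2e_1$. It lives on $\{x_1\ge2\}$ and satisfies $\|Y\|\le1$. Write $\mathsf A=\mathsf A_k(0)$. By Theorem 2,
$$\mathbb E\langle Y,\mathsf A\,(\theta Y)\,\mathsf A^*\rangle=\sum_{\omega,\omega'}\pi_\omega\pi_{\omega'}\,\mathbb E\big\langle\Xi_\omega^*Y\Xi_{\omega'},\theta(\Xi_\omega^*Y\Xi_{\omega'})\big\rangle\ge0.\tag{5.5}$$

Reflection reverses the orientation of the square. Therefore
$$\langle Y,\mathsf T_k(0)(\theta Y)\mathsf T_k(0)^*\rangle=-\frac{\langle Z_a,Z_{-a}\rangle}{\max(r,\|Z_a\|)\max(r,\|Z_{-a}\|)}.$$
Put $d_a=\mathbb E\|Z_a-Z_{-a}\|/r$. On $\mathcal E$, the integrand on the left of (5.5) is at most
$$\tfrac12(d_a+3\eta)^2-(1-\eta)^2+2\eta.$$
Elsewhere it is at most $1$. Thus (5.5) forces $d_a\ge1.34$.

By translation invariance, $\mathbb E\|Z_a-Z_b\|$ depends only on $|a-b|$. Hence, on $\mathcal E$, the $M+1$ vectors $Z_0,Z_{10},\dots,Z_{10M}$ have norms at most $1.01r$ and mutual distances at least $1.3r$. The balls of radius $0.6r$ around them are disjoint and lie in a ball of radius $1.61r$. Comparing volumes gives $M+1<3^{N^2}$, a contradiction.

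This proves the claim, and (5.4) yields $\mathbb E\|Z_1\|^2\le C/\beta$. On the small-field region, $\|H_1-1\|\le\|H_1-H_1^*\|$. Using (5.3) on its complement, we obtain
$$\mathbb E\|U^{k+1}_p-1\|^2\le C/\beta.$$
This constant is independent of $C_*$, so we may take it as $C_*$. The induction is complete. ∎

## Appendix A. Gaussian Domination: Proof of Lemma 3.1

**A Gaussian inequality.** On a finite-dimensional Euclidean space, put $\mathcal K(V,V')=e^{-\beta\|V-V'\|^2/2}$. For finite positive measures of compact support, write $\mathcal K(\rho,\rho')=\iint\mathcal K\,d\rho\,d\rho'$. We claim that every bounded $K$-Lipschitz function $g$ satisfies
$$\iint e^{\bar g(V)-\bar g(V')}\,\mathcal K(V,V')\,d\rho(V)\,d\rho'(V')\le e^{K^2/\beta}\,\mathcal K(\rho,\rho)^{1/2}\,\mathcal K(\rho',\rho')^{1/2}.\tag{A.1}$$

Let $\phi$ be a centered Gaussian vector with covariance $\beta$ times the identity, so that $\mathcal K(V,V')=\mathbb E_\phi\,e^{i\langle\phi,V-V'\rangle}$. For a real trigonometric polynomial $h=\sum_qc_qe^{i\langle q,\cdot\rangle}$, define
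$$\Gamma(V,\phi)=\sum_qc_q\exp\Big(i\langle q-\phi,V\rangle+\beta^{-1}\langle\phi,q\rangle-\beta^{-1}\|q\|^2\Big).$$
Gaussian integration gives
$$\mathbb E_\phi\big[e^{i\langle\phi,V\rangle}\Gamma(V',\phi)\big]=\mathcal K(V,V')\,\bar h(V),$$
$$\mathbb E_\phi\big[\Gamma(V,\phi)^*\,\Gamma(V',\phi)\big]=\mathcal K(V,V')\,\mathbb E_\xi\big[h(V+\xi)h(V'+\xi)\big].$$
By Cauchy–Schwarz in $\phi$, for any such measures $\rho,\rho''$,
$$\Big(\iint\bar h(V)\,\mathcal K\,d\rho\,d\rho''\Big)^2\le\mathcal K(\rho,\rho)\iint\mathcal K\;\mathbb E_\xi\big[h(V+\xi)h(V'+\xi)\big]\,d\rho''d\rho''.$$
This extends to bounded continuous $h$ by bounded pointwise approximation.

Take $h=e^g$ and $d\rho''=e^{-\bar g}d\rho'$. Jensen's inequality gives $\bar h\ge e^{\bar g}$. Gaussian concentration gives
$$\mathbb E_\xi\,e^{g(V+\xi)+g(V'+\xi)}\le e^{\bar g(V)+\bar g(V')+2K^2/\beta}.$$
Substituting these bounds proves (A.1).

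**Finite boxes.** Let $\Lambda$ be a cube of side $M$ with free boundary conditions, and set all links in direction $0$ equal to $1$ by a gauge transformation. Let $\varphi$ be the square root of the plaquette weight of one layer. The transfer operator $\mathcal T$ has kernel $\varphi(V)\mathcal K(V,V')\varphi(V')$, and it is positive semidefinite.

Multiplying this kernel by $e^{\bar g(V')-\bar g(V)}$ gives an operator of norm at most $e^{K^2/\beta}\|\mathcal T\|$. This follows from (A.1), because the norm of an operator with positive kernel is attained on nonnegative functions.

The kernel of $\mathcal T$ lies between $e^{-C_\beta M^3}$ and $1$. Its normalized positive top eigenfunction is therefore at most $e^{C_\beta M^3}$, and has overlap at least $e^{-C_\beta M^3}$ with $\varphi$. Hence
$$Z_\Lambda=\langle\varphi,\mathcal T^{M-1}\varphi\rangle\ge e^{-C_\beta M^3}\|\mathcal T\|^{M-1}.$$
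For admissible functions $g_t$ with Lipschitz constants $K_t$, it follows that
$$\Big\langle\exp\sum_t\big(\tau_{(t+1)e_0}\bar g_t-\tau_{te_0}\bar g_t\big)\Big\rangle_\Lambda\le\exp\Big(\beta^{-1}\sum_tK_t^2+C_\beta M^3\Big).\tag{A.2}$$

**Periodic states.** Let $n\ge1$ and $\lambda\in\mathbb R$, and put
$$Y=\exp\big(\lambda(\tau_{ne_0}\bar g-\bar g)-\lambda^2nK^2/\beta\big).$$
Given a periodic Gibbs state $\nu$, place translates $Y_z$ in $\Lambda$ on a lattice of periods of $\nu$, sparse enough that their bounding boxes are disjoint. Squared Lipschitz constants add over disjoint sets of links. Thus (A.2) bounds the expectation of the product of any subfamily by $e^{C_\beta M^3}$.

For $0<t<1$, expanding the product gives
$$\Big\langle\prod_z(1-t+tY_z)\Big\rangle_\Lambda\le e^{C_\beta M^3}.$$
Apply (2.1), divide by the number of translates, and let $M\to\infty$. We obtain $\nu(\log(1-t+tY))\le0$. Letting $t\downarrow0$ gives $\nu(Y)\le1$. Since $\lambda$ and $\nu$ are arbitrary, Lemma 3.1 follows. ∎

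## Appendix B. Analysis of the Block Map: Proof of Proposition 4.1

### B.1 The linearized map

Let $V$ be a configuration of $2N\times2N$ unitary matrices. A tangent vector is a family of anti-Hermitian matrices $a(x)=(a_\alpha(x))_\alpha$, describing the variation $\dot V_{x,x+e_\alpha}=a_\alpha(x)V_{x,x+e_\alpha}$. Write $\operatorname{Ad}(g)a=gag^{-1}$ and
$$(\nabla_\alpha h)(x)=\operatorname{Ad}(V_{x,x+e_\alpha})h(x+e_\alpha)-h(x).$$
Infinitesimal gauge transformations are the vectors $a=\nabla h$.

When the plaquettes are close to the identity, we modify the derivative of $S$ by a gauge transformation:
$$\mathcal Sa=DS(V)a+\nabla^{SV}\chi,\qquad\chi(x)=\sum_uw(u)\,\dot V(x+\gamma_u)\,V(x+\gamma_u)^{-1}.$$
At $V=1$ this gives $\mathcal Sa=w*a$. Gauge covariance gives the exact identity
$$\mathcal S\nabla h=\nabla^{SV}h',\qquad h'(x)=\sum_uw(u)\operatorname{Ad}(V(x+\gamma_u))\,h(x+u).\tag{B.1}$$
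Apply $\mathcal S$ twice, at $V$ and at $SV$, and then differentiate the product of two consecutive links. This defines a tangent vector $\hat a$ to the block configuration $\hat V$. Hats will denote quantities at the next level.

Let $f(x)$ be the triple of logarithms of the plaquettes based at $x$. Define $\delta=\delta(z)$ from $V$ as in Section 4.1. Let $|a|_z$ and $|\nabla a|_z$ be the maxima of $\|a\|$ and $\|\nabla a\|$ in $2z+[-8,8]^3$, and put
$$\mathfrak e=|\nabla a|_z+\delta\,|a|_z.$$
The *gauge at $x$* is the one in which $V(x+\gamma_u)=1$ for all $u$. In the gauge at $2z$, nearby links are $1+O(\delta)$, and nearby values of $a$ are $a(2z)+O(\mathfrak e)$.

**Lemma B.1 (Normal form).** *There are fixed bilinear maps $c_\alpha$ and $E_{\alpha,v}$, equivariant under conjugation and with $v$ in a finite set, with the following property. Put $b_\alpha(x)=a_\alpha(x)-\frac13c_\alpha(f(x),a(x))$. If $\delta(z)$ is small, then in the gauge at $2z$,*
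$$\tfrac12\hat b_\alpha(z)=m_\alpha(z)+\sum_vE_{\alpha,v}\big(f(2z+v),a(2z)\big)+O(\delta\mathfrak e).\tag{B.2}$$
*Here*
$$m_\alpha(z)=\sum_\omega\pi_\omega\operatorname{Ad}(g_\omega)\,b_\alpha(2z+v_\omega),$$
*where $\pi$ is a fixed probability distribution on a finite set, $v_\omega$ has law $p_\alpha$, and the $g_\omega=1+O(\delta)$ are unitary. Moreover,*
$$\sum_{v\in v_0+2\mathbb Z^3}E_{\alpha,v}=0\qquad\text{for every }v_0.\tag{B.3}$$

*Proof.* In the gauge at $x$, the logarithm of each nearby link is a fixed linear combination of nearby values of $f$, up to $O(\delta^2)$. Taylor's formula therefore gives
$$(\mathcal Sa)_\alpha(x)=\sum_uw(u)\,a_\alpha(x+u)+\sum_vc_{\alpha,v}\big(f(x+v),a(x)\big)+O(\delta\mathfrak e),\tag{B.4}$$
with equivariant bilinear maps $c_{\alpha,v}$ independent of $x$. The plaquette logarithms of $SV$ equal $w*f+O(\delta^2)$.

Changing to the gauge at $2z$ conjugates the terms of the first sum in (B.4) by unitaries $1+O(\delta)$. It changes the second sum only by $O(\delta\mathfrak e)$. Apply (B.4) twice and multiply the two links. Then $\frac12\hat a_\alpha(z)$ is the convex combination defining $m_\alpha$, with $a$ in place of $b$, plus
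$$\sum_v(w*\tilde c_\alpha)_v\big(f(2z+v),a(2z)\big)+O(\delta\mathfrak e),\qquad\tilde c_{\alpha,v}=c_{\alpha,v}+c_{\alpha,v-e_\alpha}.$$
The convolution with $w$ occurs in both contributions: the inner correction is averaged afterwards, and the outer correction involves the already averaged curvature. Put $c_\alpha=\sum_v\tilde c_{\alpha,v}$. By (4.1), the coefficients above sum to $\frac18c_\alpha$ over each class modulo $2\mathbb Z^3$.

Replacing $a$ by $b$ in the convex combination adds a term whose coefficients have class sums $\frac13\cdot\frac18c_\alpha$. Each component of $\hat f(z)$ is four times an average of that component of $f$, with weights satisfying (4.1), up to $O(\delta^2)$. Also $\frac12\hat a(z)=a(2z)+O(\mathfrak e)$. Passing from $\hat a$ to $\hat b$ therefore adds class sums $-\frac43\cdot\frac18c_\alpha$. Since $1+\frac13-\frac43=0$, we obtain (B.3). ∎

### B.2 A weighted estimate

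**Lemma B.2.** *There are $\kappa,\varepsilon>0$ with the following property. Let $a$ be finitely supported and $\Omega_\alpha\ge0$, and define $\hat\Omega$ by the recursion (4.2). Assume that $\Omega_\alpha(x)\le2\varepsilon$ and $\hat\Omega_\alpha(z)\le2\varepsilon$ whenever $x$ and $2z$ are within distance $20$ of the support of $a$. Put $\psi=(1+\kappa\Omega)^{1/2}$. Then*
$$2\sum_{z,\alpha}\frac{\|\hat b_\alpha(z)\|^2}{\hat\psi_\alpha(z)}\le\sum_{x,\alpha}\frac{\|b_\alpha(x)\|^2}{\psi_\alpha(x)}.\tag{B.5}$$

*Proof.* Only points near the support contribute, and there $\delta^2\le2\varepsilon$. We choose $\varepsilon$ after $\kappa$, so that $2\kappa\varepsilon\le1$ and $\kappa\delta\le1$. All constants below are then independent of $\kappa$. Denote the right side of (B.5) by $\mathcal N$, and put $y=b/\psi$.

*Step 1: The gain from averaging.* Fix $z$ and $\alpha$. Let $b_\omega$ be the conjugated terms in $m=m_\alpha(z)$, and let $\psi_\omega$ be their weights. Put
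$$\psi_\circ=\Big(\sum_\omega\pi_\omega\psi_\omega^2\Big)^{1/2},\qquad y_\circ=m/\psi_\circ.$$
Expanding squares gives
$$\sum_\omega\pi_\omega\frac{\|b_\omega\|^2}{\psi_\omega}=\frac{\|m\|^2}{\psi_\circ}+D_\alpha(z),\tag{B.6}$$
where
$$D_\alpha(z)=\sum_\omega\pi_\omega\Big(\frac{\|b_\omega-\psi_\omega y_\circ\|^2}{\psi_\omega}+\frac{\|y_\circ\|^2(\psi_\omega-\psi_\circ)^2}{2\psi_\circ}\Big).$$
In particular, $\|b_\omega-m\|+\|b_\omega/\psi_\omega-y_\circ\|\le CD_\alpha(z)^{1/2}$. By (4.1), the left side of (B.6) sums over $z,\alpha$ to $\mathcal N/8$.

Define
$$D(z)=\sum_\alpha D_\alpha(z),\quad J(z)=|\nabla b|_z+|\nabla y|_z,\quad\mathcal D=\sum_zD(z),\quad\mathcal R=\sum_z\delta(z)^2|b|_z^2.$$
Every link has both endpoints in $2z+[-2,2]^3$ for some $z$, and $p_\alpha$ is positive on $[-2,2]^3$. Hence
$$\sum_zJ(z)^2\le C(\mathcal D+\mathcal R).\tag{B.7}$$
We also have $\mathfrak e\le C(J+\delta|b|_z)$ and $|b|_z\le C(\|m(z)\|+J)$. For small $\varepsilon$, the last bound and (B.7) give
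$$\mathcal R\le C\sum_z\delta^2\|m(z)\|^2+C\varepsilon\,\mathcal D.\tag{B.8}$$

*Step 2: Cancellation of the first-order term.* Let $E_\alpha(z)$ be the sum over $v$ in (B.2). Since $\hat\psi^2=\psi_\circ^2+\kappa\delta^2$,
$$\frac{\|\frac12\hat b_\alpha(z)\|^2}{\hat\psi_\alpha(z)}\le\frac{\|m\|^2}{\psi_\circ}-c\kappa\delta^2\|m\|^2+2\langle y_\circ,E_\alpha(z)\rangle+C\delta|b|_z\big(J+\delta|b|_z\big).$$
In the term of $\langle y_\circ,E_\alpha(z)\rangle$ indexed by $v$, put $x=2z+v$. Replace $y_\circ$ by $y_\alpha(x)$ and $a(2z)$ by $a(x)$. The error is at most $C\delta|b|_z(D^{1/2}+J+\delta|b|_z)$. The resulting expression,
$$\big\langle y_\alpha(x),E_{\alpha,v}(f(x),a(x))\big\rangle,$$
is gauge invariant. For fixed $x$, its sum over $2z+v=x$ vanishes by (B.3).

*Step 3: Absorbing the errors.* Sum over $z,\alpha$, and use (B.6), (B.7) and Young's inequality. We find
$$\frac14\sum_{z,\alpha}\frac{\|\hat b_\alpha(z)\|^2}{\hat\psi_\alpha(z)}\le\frac{\mathcal N}8-\frac{\mathcal D}2-c\kappa\sum_z\delta^2\|m(z)\|^2+C\mathcal R.$$
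By (B.8), the last term is absorbed if $\kappa$ is large and then $\varepsilon$ is small. ∎

### B.3 Proof of Item 1

We first note that the polar part is $2$-Lipschitz on matrices whose singular values are at least $\frac12$. Indeed, the polar part of such a matrix $X$ is the nearest-point projection of $2X$ onto the convex set of contractions.

To compare two configurations, use their direct sum $V^j=U^j\oplus U'^j$. Its accumulated curvature is the sum of the two accumulated curvatures, so it is at most $2\varepsilon$ in the relevant region. Start from
$$h^0=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Define $h^{j+1}$ by applying the average in (B.1) twice and restricting to even sites. Then
$$h^j=\begin{pmatrix}0&\zeta^j\\-\zeta^{j*}&0\end{pmatrix},\qquad\|\nabla_\alpha h^j(x)\|=\sqrt2\,\big\|U^j_{xx'}\,\zeta^j(x')\,(U'^j_{xx'})^*-\zeta^j(x)\big\|,$$
where $x'=x+e_\alpha$ and each $\zeta^j(x)$ is a contraction.

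Let $a^0$ equal $\nabla h^0$ on the links of $Q_k(r+2)$ and vanish elsewhere. Put $a^{j+1}=\widehat{a^j}$ and $\Delta=\|X-X'\|_{Q_k(r+2)}$. By (B.1), $a^j=\nabla h^j$ on all links that influence $[-r,r]^3$ at level $k$.

The support of $a^j$ stays within distance $4$ of $Q_{k-j}(r+2)$, so Lemma B.2 applies at every step. The weights are bounded, and $\|b\|$ is comparable to $\|a\|$. Consequently,
$$\|a^j\|^2\le C\,2^{-j}\Delta^2\qquad(j\le k),\tag{B.9}$$
with $C$ independent of $j$.

It remains to make $\zeta^k$ unitary. Put $n_j=N-\|\zeta^j\|^2$, so that $n_0=0$. An averaging step decreases the mean squared norm by the variance of the averaged terms. Thus, at the sites that influence $[-r,r]^3$,
$$n_{j+1}(z)\le\sum_v(w*w)(v)\,n_j(2z+v)+C\,|a^j|_z^2.$$
By (4.1), an $i$-fold iterate of this averaging and decimation has all weights at most $8^{-i}$. Therefore, on $[-r,r]^3$,
$$n_k\le C\sum_{j<k}8^{-(k-j)}\|a^j\|^2\le C\,2^{-k}\Delta^2.$$

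If the last bound exceeds $\frac12$, Item 1 is trivial because unitary matrices are bounded. Otherwise all singular values of $\zeta^k$ are at least $\frac12$. Its polar part is then the required gauge transformation, by (B.9) and the Lipschitz property noted above. ∎

### B.4 Proof of Item 2

Iterating (4.2) gives
$$\Omega^{k+1}_\alpha(0)=\sum_{j\le k}\sum_yq_j(y)\,\delta_j(y)^2,\qquad0\le q_j(y)\le8^{-(k-j)},$$
where $q_j(y)=0$ unless $2^{j+1}y\in Q_k(6)$. For $X,X'\in\mathcal G_k(70)$, Item 1 bounds $|\delta_j(y)-\delta_j'(y)|$ by $C2^{-j/2}$ times the norm of $X-X'$ on $2^{j+1}y+Q_j(12)$. For fixed $j$, these cubes have bounded overlap. The triangle inequality in $\ell^2$ gives
$$\big|\Omega^{k+1}_\alpha(0)^{1/2}-\Omega'^{\,k+1}_\alpha(0)^{1/2}\big|^2\le C\sum_{j\le k}8^{-(k-j)}2^{-j}\|X-X'\|^2\le C2^{-k}\|X-X'\|^2.\qquad∎$$

### B.5 Proof of Item 3

At level $0$, take $\Xi$ to be the product of $U$ from $y+2e_1$ to $y$. The expected error is at most $C\beta^{-1/2}$.

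For the inductive step, put $x=2y+4e_1$. Given $u,u'\in\{-1,0,1\}^3$, put $v=u+u'$ and $v_\perp=(0,v_2,v_3)$. Let $L_{u,u'}$ be the product of three transports:

1. $SU^j$ along $x+\gamma_u$;
2. $U^j$ along $x+u+\gamma_{u'}$;
3. $U^j$ along the segment from $x+v$ to $2y+v_\perp+2e_1$.

It depends only on level-$j$ links in $\{x_1\ge2\}$, hence only on original links in $\{x_1\ge2\}$. We claim that
$$\Big\|\mathsf T_{j+1}(y)-\sum_{u,u'}w(u)w(u')\,L_{u,u'}\,\mathsf T_j(2y+v_\perp)\,(\theta L_{u,u'})^*\Big\|\le C\,\delta_j(y)^2.\tag{B.10}$$

This is trivial unless $\delta_j(y)$ is small. In that case, use the gauge at $2y$ and compare first-order terms. Along a straight line, the connecting paths in the linearization of $S$ telescope. Hence, to first order, $\mathsf T_{j+1}(y)$ is the average of the lines translated by $v$, with connecting paths at their two ends.

Split each translated line at $x_1=\pm2$. The first two pieces are $L_{u,u'}$ and $\mathsf T_j(2y+v_\perp)$. The last is $(\theta L_{\tilde u,\tilde u'})^*$, where a tilde reverses the first coordinate. First-order contributions add, and $w(\tilde u)=w(u)$. We may therefore drop the tildes in the average, which proves (B.10).

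Now define
$$\mathsf A_{j+1}(y)=\sum_{u,u'}w(u)w(u')\,L_{u,u'}\,\mathsf A_j(2y+v_\perp)\,(\theta L_{u,u'})^*.$$
It has the stated form and support. Since each $L_{u,u'}$ is unitary, (B.10) shows that the expected error increases by at most $C\,\mathbb E\,\delta_j(0)^2$. Summing over $j$ proves Item 3. ∎
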